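\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Power-law growth on $\R\times\T^2$]{On generic power-law growth of Sobolev norms for the cubic defocusing nonlinear Schr\"odinger equation on $\R\times\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $s>1$, the solution of the defocusing cubic Schr\"odinger equation on $\R\times\T^2$ with Baire generic data in $H^s$ has $H^s$ norm larger than $t^{c(s-1)}$ along a sequence of times, where $c>0$ is absolute. For a dense set of data this holds at all large times. The solutions are built from small large-scale profiles, each of which carries an energy cascade of the resonant system.
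\end{abstract}

\section{Introduction}

This paper is about the long-time behavior of solutions of
\begin{equation}\label{NLS}
(i\partial_t+\Delta_{\R\times\T^2})u=|u|^2u,\qquad u(0)=u_0\in H^s(\R\times\T^2),\quad s>1,
\end{equation}
where $\T=\R/2\pi\Z$. Solutions are global, and the mass and the energy bound their $H^1$ norm. Growth of a higher norm therefore measures a transfer of energy to small scales. In the periodic setting, Bourgain \cite{Bo00} asked whether such growth can be unbounded and how fast it can be. He conjectured that it is slower than every power of $t$ (see also the introduction of \cite{GK}). We show that on $\R\times\T^2$ the analogous statement fails for generic data.

Upper bounds by a power of $t$ go back to Bourgain \cite{Bo96} and Staffilani \cite{St}; see \cite{DDMYY} for recent bounds and references on waveguides. Lower bounds are scarcer. On $\T^2$, Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} obtained arbitrarily large finite growth from small data, and Guardia--Kaloshin \cite{GK} estimated the time it takes. Hani \cite{Ha} found unbounded orbits of the resonant system. Recently Chen \cite{Ch} announced infinite cascades on the square torus. Solutions on $\T^2$ have infinite mass on $\R\times\T^2$, and we make no use of that work.

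The closest earlier result is due to Hani--Pausader--Tzvetkov--Visciglia \cite{HPTV}. They proved that small localized solutions of \eqref{NLS} follow the resonant system in the time variable $\pi\ln t$. For integers $s\ge30$ they deduced the existence of solutions with
\begin{equation}\label{old}
\|u(t_k)\|_{H^s}\gtrsim\exp\big(c(\log\log t_k)^{1/2}\big)
\end{equation}
along a sequence $t_k\to\infty$. To our knowledge this is the best lower bound known for \eqref{NLS}. Our main result replaces it by a power of $t$.

\begin{theorem}\label{Thm1}
There is an absolute constant $c>0$ such that, for every $s>1$:
\begin{enumerate}
\item the data $u_0\in H^s(\R\times\T^2)$ for which the solution of \eqref{NLS} satisfies
\[
\limsup_{t\to+\infty}\ t^{-c(s-1)}\|u(t)\|_{H^s}=+\infty
\]
form a dense $G_\delta$ subset of $H^s$;
\item the data for which $t^{-c(s-1)}\|u(t)\|_{H^s}\to+\infty$ as $t\to+\infty$ are dense in $H^s$.
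\end{enumerate}
\end{theorem}

The data may in particular be arbitrarily small. The phenomenon also occurs in the Fr\'echet space $H^\infty=\bigcap_sH^s$. Let $P_{\ge M}$ be the projection on the frequencies $|n|\ge M$ of the periodic variable.

\begin{theorem}\label{Thm2}
There are absolute constants $c,s_0>0$ such that the data for which
\begin{equation}\label{smooth}
\limsup_{t\to+\infty}\ t^{cs_0}\|P_{\ge t^c}u(t)\|_{L^2}=+\infty
\end{equation}
form a dense $G_\delta$ subset of $H^\infty(\R\times\T^2)$. For a dense set of data the upper limit is a limit.
\end{theorem}

For such data, $t^{-c(s-s_0)}\|u(t)\|_{H^s}$ is unbounded for all $s>s_0$ at once. We have not computed $c$, and the proof does not give its best value. We claim no spatial decay of the data, so there is no conflict with the asymptotics of \cite{HPTV}. The proof has three parts.

\subsection{Large-scale profiles}
The starting point is an idea of Hani and Pausader \cite{HP}. In their work on scattering for the quintic equation on $\R\times\T^2$, they showed that data which vary slowly along $\R$ evolve on two time scales. The fast motion is the linear flow on $\T^2$. The slow motion is a resonant system, which a normal form isolates.

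For the cubic equation, the profile $a\phi(x/\lambda,y)$ has size $a\lambda^{1/2}$, nonlinear time $a^{-2}$ and dispersive time $\lambda^2$. In the range
\[
a^{-1}\ll\lambda\ll a^{-2}
\]
it is small, yet it undergoes many nonlinear times before it disperses. During that period it follows the resonant system in the variable $a^2t$, rather than $\ln t$. We need a version of this approximation in which all losses are polynomial. We obtain it with norms that are analytic in $x$, a device familiar from semiclassical analysis \cite{Ge}.

\subsection{A cascade in the resonant system}
We then need a resonant solution whose duration, frequencies and sensitivity to perturbations are all polynomial in the growth it produces. We do not use the heteroclinic chain of \cite{CKSTT}. Instead we put a periodic solution on the four vertices of a unit square, and add a small perturbation with four modes in each of infinitely many generations. The background turns four-wave interactions into three-wave interactions, as a condensate does in wave turbulence \cite{DNPZ}. On average the perturbation solves
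\begin{equation}\label{shell}
\partial_\tau b_j=b_{j-1}^2-2b_jb_{j+1},
\end{equation}
which is a dyadic model of the type studied in \cite{DN,KP}. Its positive solutions move energy monotonically to higher generations and obey $b_j\lesssim1/\tau$. A related decay was found by Barbato--Flandoli--Morandin \cite{BFM}. This one bound gives both the cascade and a polynomial estimate for the linearized flow.

\subsection{Superposition of profiles and end of the proof}
Profiles that are far apart in $x$ do not interact on a bounded time interval. We may thus add to any smooth datum one small profile for each dyadic range of times. Genericity then follows from Baire's theorem, as in \cite{Ha,GG}.

Section \ref{Not} introduces the resonant system and our norms. The cascade is constructed in Section \ref{Cas} and transferred to \eqref{NLS} in Section \ref{LS}. The theorems are proved in Section \ref{Sup}. Three elementary lemmas are proved in the Appendix.

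\section{Notation and function spaces}\label{Not}

\subsection{Notation}
Points of $\R\times\T^2$ are written $(x,y)$. We identify $\Z^2$ with $\Z[i]$, write $z\cdot z'=\operatorname{Re}(z\overline{z'})$, and set $\beta=(1+i)/2$. Functions on $\T^2$ are identified with their Fourier coefficients.

We use the standard fact that \eqref{NLS} defines a continuous global flow $S(t)$ on $H^s$ for each $s\ge1$, and hence on $H^\infty$. The equation is energy-subcritical, and this follows from the Strichartz estimates of \cite[Section 3]{HP}, the local theory of \cite{Bo93} and the conservation laws.

Define
\[
\mathcal N_t(f,g,h)=e^{-it\Delta_y}\big(e^{it\Delta_y}f\ \overline{e^{it\Delta_y}g}\ e^{it\Delta_y}h\big).
\]
This is $2\pi$-periodic in $t$. Its average $\mathcal R(f,g,h)$ has coefficients $\sum f_{n_1}\overline{g_{n_2}}h_{n_3}$, summed over
\[
n_1-n_2+n_3=n,\qquad |n_1|^2-|n_2|^2+|n_3|^2=|n|^2.
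\]
We write $\mathcal R(G)=\mathcal R(G,G,G)$, and similarly for other trilinear maps. The resonant system is
\begin{equation}\label{RS}
i\partial_tG=\mathcal R(G).
\end{equation}
It is invariant under translations of the frequency lattice. One has $\mathcal R(G)=2\|G\|_{\ell^2}^2G+\mathcal Q(G)$, where
\begin{equation}\label{Q}
\mathcal Q(G)_n=-|G_n|^2G_n+2\sum G_{n_1}\overline{G_{n_2}}G_{n_3}.
\end{equation}
The last sum runs over the nondegenerate rectangles with vertices $n,n_1,n_2,n_3$, with $n_2$ opposite to $n$. The $\ell^2$ norm is conserved, so the flows of \eqref{RS} and of $i\partial_tG=\mathcal Q(G)$ are related by
\begin{equation}\label{gauge}
\Phi^{\mathcal R}_t(g)=e^{-2it\|g\|_{\ell^2}^2}\,\Phi^{\mathcal Q}_t(g).
\end{equation}

\subsection{Function spaces}
For $L\ge1$, let $h_L$ be the Hilbert space with norm
\[
\|g\|^2=\sum_nm(n)^2|g_n|^2,\qquad m(n)=1+|n-\beta|^2/L^2.
\]
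We have $\|g\|_{\ell^1}\lesssim L\|g\|$, and $m(n)\lesssim\sum_jm(n_j)$ when $n=n_1-n_2+n_3$. Hence
\begin{equation}\label{alg}
\|\mathcal N_t(f,g,h)\|+\|\mathcal R(f,g,h)\|\lesssim L^2\|f\|\|g\|\|h\|.
\end{equation}
The resonant part satisfies a better bound. Bourgain's bilinear estimate \cite{Bo93} (see also \cite{BGT}) states that
\[
\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^2([0,2\pi]\times\T^2)}\lesssim_\gamma\|f\|_{L^2}\|g\|_{H^\gamma},\qquad\gamma>0.
\]
Put the weight on the input of largest frequency and argue by duality. Since $\|g\|_{H^\gamma}\lesssim L^\gamma\|g\|$ for $0<\gamma\le1$, this gives
\begin{equation}\label{bil}
\|\mathcal R(|f|,|g|,|h|)\|\lesssim_\gamma L^{2\gamma}\|f\|\|g\|\|h\|,
\end{equation}
where absolute values are taken on the coefficients. The same bound then holds for any part of the sum defining $\mathcal R$.

\begin{definition}
Let $K\ge2$. A solution $G\in C([0,T_1];h_L)$ of \eqref{RS} is \emph{$K$-stable} if $L,T_1\le K$, $\sup_t\|G(t)\|\le K$, and the propagator from $t'$ to $t$ of the linearization of \eqref{RS} at $G$ has norm at most $K$ on $h_L$ whenever $0\le t'\le t\le T_1$.
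\end{definition}

\section{A cascade for the resonant system}\label{Cas}

This section proves the following result.

\begin{proposition}\label{CasProp}
There are absolute constants $C_0,N_0,c_1>0$ with the following property. Let $T$ be large, let $\eps=T^{-C_0}$, let $N\in[N_0,\eps^{-1}]$ be an integer, and let $L=NT$. Then \eqref{RS} has an $\eps^{-2}$-stable solution $G\in C([0,T/\eps];h_L)$ such that $G(0)$ is a trigonometric polynomial,
\begin{equation}\label{G0}
\|G(0)\|_{H^\ell}\lesssim_\ell1+\eps N^\ell\qquad(\ell\ge0),
\end{equation}
and
\begin{equation}\label{GT}
\|P_{\ge c_1NT}G(t)\|_{\ell^2}\gtrsim\eps/T\qquad\text{for }T/4\le\eps t\le T.
\end{equation}
\end{proposition}

In this section we translate the frequencies by $-\beta$. They then lie in $\mathbb L=\Z[i]-\beta$, and $m(n)=1+|n|^2/L^2$. We write $X\lessapprox Y$ if $X\le T^CY$ for all large $T$, with $C$ independent of $C_0$ and $N$. The constant $C_0$ is chosen last. By \eqref{bil} with $2\gamma=1/(C_0+1)$, every part of $\mathcal Q$ has norm $\lessapprox1$ as a trilinear map on $h_L$.

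\subsection{The frequency set}
Let $\Sq=\{\pm\beta,\pm i\beta\}$, a unit square in $\mathbb L$, and let $Z=N(2+i)$. For $\zeta=(1+i)^ji^k$, with $j\ge0$ and $k\in\Z/4\Z$, set
\[
\omega(\zeta)=\beta\zeta/\overline\zeta\in\Sq,\qquad p(\zeta)=Z\zeta+\omega(\zeta)\in\mathbb L.
\]
Let $\Lambda_j$ be the set of the four points $p(\zeta)$ with a given $j$, and let $\Lambda=\bigcup_j\Lambda_j$. For large $N$ all these points are distinct and lie outside $\Sq$, and $|p|\simeq N2^{j/2}$ on $\Lambda_j$.

With $w=-i\omega(\zeta)\in\Sq$ one checks that
\[
p(i\zeta)-w=i\big(p(\zeta)-w\big),\qquad p(\zeta)+p(i\zeta)=p((1+i)\zeta)+w.
\]
These four points therefore form a square, which we call a \emph{family}. Its \emph{parents} are $p(\zeta)$ and $p(i\zeta)$. Its \emph{child} is $p((1+i)\zeta)$, opposite to $w$. Each point of $\Lambda$ is a parent in two families, and each point of $\Lambda\setminus\Lambda_0$ is the child of one. The offset $\omega(\zeta)$ is there to exclude all other interactions with $\Sq$.

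\begin{lemma}\label{Geo}
If $N_0$ is large enough, nondegenerate rectangles in $\mathbb L$ have the following properties.
\begin{enumerate}
\item A rectangle with two opposite vertices in $\Sq$ is $\Sq$ itself.
\item No rectangle has two vertices in $\Sq$ and one in $\Lambda$.
\item A rectangle with one vertex in $\Sq$ and two in $\Lambda$ is a family.
\item Each $n\notin\Sq$ is a vertex of at most $16$ rectangles in which one neighbor of $n$ is in $\Sq$ and the other is in $\Lambda$.
\end{enumerate}
\end{lemma}

Split a sequence into its part $V$ on $\Sq$ and its part $W$ off $\Sq$, and sort the rectangles in \eqref{Q} by their number of vertices in $\Sq$. By Lemma \ref{Geo}(1), this number is never three. The equation $i\partial_tG=\mathcal Q(G)$ becomes
\begin{equation}\label{VW}
\begin{split}
i\partial_tV&=\mathcal Q(V)+\mathcal D(V;W,W)+\mathcal C_1(W),\\
i\partial_tW&=\mathcal A(V)W+\mathcal T(V;W,W)+\mathcal C_2(W).
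\end{split}
\end{equation}
Here $\mathcal C_1,\mathcal C_2$ are cubic and $\mathcal A$ is quadratic in $V$. The maps $\mathcal D,\mathcal T$ are real-linear in $V$, and symmetric and real-bilinear in their last two arguments. We record three facts.

(a) The operator $\mathcal A(V)$ is self-adjoint on $h_L$. Indeed, by Lemma \ref{Geo}(1) it comes from rectangles with consecutive vertices $n,n',w',w$, where $w,w'\in\Sq$. The corresponding entries $2V_w\overline{V_{w'}}$ and $2V_{w'}\overline{V_w}$ are conjugate. Also $|w|=|w'|$, which forces $m(n)=m(n')$.

(b) If $B$ is supported in $\Lambda$, then $\mathcal A(V)B=0$ and $\mathcal D(V;B,\cdot)=0$, by Lemma \ref{Geo}(2).

(c) If $B$ is supported in $\Lambda$, so is $\mathcal T(V;B,B)$, by Lemma \ref{Geo}(3). If moreover $V\equiv\kappa\in\R$ on $\Sq$ and $B\equiv B_j$ on $\Lambda_j$, then on $\Lambda_j$
\begin{equation}\label{TBB}
\mathcal T(V;B,B)=2\kappa B_{j-1}^2+4\kappa\overline{B_j}B_{j+1},\qquad B_{-1}=0.
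\end{equation}

\subsection{The background and the dyadic model}
For $W=0$, the system \eqref{VW} reduces to
\begin{equation}\label{square}
i\partial_tV_w=-|V_w|^2V_w+2V_{iw}V_{-iw}\overline{V_{-w}},\qquad w\in\Sq.
\end{equation}
The background must have a nonzero time average in order to drive the cascade.

\begin{lemma}\label{Per}
The system \eqref{square} has a periodic solution $V_*$ whose four components have the same time average $\kappa>0$. Its orbit has a compact neighborhood $\mathcal U\subset\C^4$ with smooth coordinates $(I,\vartheta)$, ranging over the product of a closed ball and $\T^4$, in which \eqref{square} reads $\dot I=0$, $\dot\vartheta=\Omega(I)$.
\end{lemma}

\begin{lemma}\label{Dya}
The system \eqref{shell}, $j\ge0$, with $b_{-1}=0$, $b_0(0)=1$ and $b_j(0)=0$ for $j\ge1$, has a global nonnegative solution with $\sum_j2^jb_j^2=1$. There is $c_2>0$ such that, for large $T$,
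\begin{align}
\sup_jb_j(\tau)+T^{-2}\sum_j2^jb_j(\tau)&\lesssim(1+\tau)^{-1}&&\text{for }0\le\tau\le T,\label{decay}\\
\sum_{2^j\ge c_2T^2}b_j(\tau)^2&\gtrsim T^{-2}&&\text{for }T/4\le\tau\le T.\label{front}
\end{align}
On $[0,T]$, $b_j$ tends to zero doubly exponentially in $j$, uniformly in $\tau$.
\end{lemma}

Define $B(\tau)=ib_j(\tau)/(2\kappa)$ on $\Lambda_j$ and $B(\tau)=0$ elsewhere. Then $B\in C^1([0,T];h_L)$ and $\|B\|\lesssim1$. By \eqref{TBB},
\begin{equation}\label{Beq}
i\partial_\tau B=\mathcal T(\kappa;B,B),
\end{equation}
where $\kappa$ stands for the constant vector on $\Sq$. The next estimate is the source of the polynomial stability.

\begin{lemma}\label{Energy}
If $V\in\mathcal U$, $0\le\tau\le T$, and $Y\in h_L$ vanishes on $\Sq$, then
\[
\big|\operatorname{Im}\langle\mathcal T(V;B(\tau),Y),Y\rangle_{h_L}\big|\lesssim(1+\tau)^{-1}\|Y\|^2,
\]
with an absolute constant.
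\end{lemma}

\begin{proof}
The left side is a sum over rectangles with vertices $w\in\Sq$, $p\in\Lambda$ and $n,n'\notin\Sq$. Recall that $|p|^2/L^2\lesssim2^jT^{-2}$ on $\Lambda_j$.

Suppose first that $w$ and $p$ are adjacent, say $n+w=n'+p$. Such a rectangle contributes a fixed real multiple of
\[
m(n)^2\,\overline{V_w}B_pY_{n'}\overline{Y_n}+m(n')^2\,V_w\overline{B_p}Y_n\overline{Y_{n'}}.
\]
Since $|n|^2-|n'|^2=|p|^2-|w|^2$, we have
\[
|m(n)^2-m(n')^2|\le2|p|^2L^{-2}m(n)m(n').
\]
Take the imaginary part and apply the Cauchy--Schwarz inequality in $n$, for fixed $(w,p)$. The total is $\lesssim T^{-2}\sum_j2^jb_j\,\|Y\|^2$.

Suppose now that $w$ and $p$ are opposite. Then $|n|^2+|n'|^2=|p|^2+|w|^2$, so that $m(n),m(n')\le2m(p)$. The rectangle contributes at most a constant times
\[
m(p)|B_p|\big(m(n)^2|Y_n|^2+m(n')^2|Y_{n'}|^2\big).
\]
By Lemma \ref{Geo}(4), the total is $\lesssim\sup_j(1+2^jT^{-2})b_j\,\|Y\|^2$. Both totals are controlled by \eqref{decay}.
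\end{proof}

\subsection{Stability and proof of Proposition \ref{CasProp}}
From now on $B$ is evaluated at $\tau=\eps t$.

\begin{lemma}\label{Stab}
Let $C_0$ be large, let $J=[t_0,t_1]\subset[0,T/\eps]$, and let $\eps^2\le\eta\le\eps^{7/4}$. Let $(V,W)$ solve \eqref{VW} on $J$, and let $(V',W')$ solve \eqref{VW} with forcing terms $(f,g)$ added to the right side. Assume that on $J$
\[
V,V'\in\mathcal U,\qquad\|W-\eps B\|\le\eps^{7/4},\qquad\|W'-\eps B\|\le\eta.
\]
Set
\[
d_1=|V-V'|(t_0)+\int_J|f|,\qquad d_2=\|W-W'\|(t_0)+\int_J\|g\|.
\]
Then $\mathsf v=\sup_J|V-V'|$ and $\mathsf w=\sup_J\|W-W'\|$ satisfy
\begin{equation}\label{stab}
\mathsf w\lessapprox d_2+\eps^{-2}\eta\,d_1,\qquad\mathsf v\lessapprox\eps^{-1}d_1+\eps^{-1/4}\mathsf w.
\end{equation}
\end{lemma}

\begin{proof}
Write $E=W-\eps B$ and $E'=W'-\eps B$. By (b), $V$ solves \eqref{square} with the forcing $\Theta=\mathcal D(V;E,E)+\mathcal C_1(W)$. Define $\Theta'$ in the same way. Then
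\[
|\Theta|\lessapprox\eps^3,\qquad|\Theta-\Theta'|\lessapprox\eps^{7/2}\mathsf v+\eps^{7/4}\mathsf w.
\]
In the coordinates of Lemma \ref{Per}, the forcing enters the equations for $I$ and $\vartheta$ linearly, with smooth coefficients. Estimating first $I-I'$ and then $\vartheta-\vartheta'$ gives
\[
\mathsf v\lesssim(1+|J|)\Big(d_1+\int_J\big(|\Theta-\Theta'|+|\Theta|\,\mathsf v\big)\Big)
\lessapprox\eps^{-1}d_1+\eps\,\mathsf v+\eps^{-1/4}\mathsf w.
\]
For large $C_0$ the middle term is absorbed, which proves the second inequality in \eqref{stab}.

Let $Y=W-W'$. Using (b) again, we find
\begin{align*}
i\partial_tY={}&\mathcal A(V)Y+2\eps\mathcal T(V;B,Y)+\big(\mathcal A(V)-\mathcal A(V')\big)E'+\mathcal T(V;E+E',Y)\\
&+\mathcal T(V-V';W',W')+\mathcal C_2(W)-\mathcal C_2(W')-g.
\end{align*}
By (a) and Lemma \ref{Energy},
\[
\partial_t\|Y\|\le\frac{C\eps}{1+\eps t}\|Y\|+T^C\big(\eps^{7/4}\mathsf w+\eta\,\mathsf v\big)+\|g\|.
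\]
The Gronwall factor is at most $(1+T)^C$, and so
\[
\mathsf w\lessapprox d_2+\eps^{3/4}\mathsf w+\eps^{-1}\eta\,\mathsf v\lessapprox d_2+\eps^{-2}\eta\,d_1+\eps^{1/2}\mathsf w.
\]
The last term is again absorbed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{CasProp}]
The function $\widetilde V(t)=\int_0^t(V_*-\kappa)$ is bounded, by Lemma \ref{Per}. Set
\[
V'=V_*,\qquad W'=\eps B-i\eps^2\mathcal T(\widetilde V;B,B).
\]
Then $W'$ is supported in $\Lambda$ by (c), and $\|W'-\eps B\|\lessapprox\eps^2$. By \eqref{Beq},
\[
\|i\partial_tW'-\eps^2\mathcal T(V_*;B,B)\|\lessapprox\eps^3.
\]
In view of (b), $(V',W')$ solves \eqref{VW} on $[0,T/\eps]$ with forcing terms of size $\lessapprox\eps^3$.

Let $(V,W)$ be the exact solution of \eqref{VW} with the same data $(V_*(0),\eps B(0))$. These data are supported on eight frequencies and satisfy \eqref{G0}. As long as $V\in\mathcal U$ and $\|W-\eps B\|\le\eps^{7/4}$, Lemma \ref{Stab} applies with $\eta,d_1,d_2\lessapprox\eps^2$. It gives
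\begin{equation}\label{close}
\|W-\eps B\|\lessapprox\eps^2,\qquad|V-V_*|\lessapprox\eps.
\end{equation}
For large $C_0$ this strictly improves both assumptions. By continuity, the solution exists and satisfies \eqref{close} on all of $[0,T/\eps]$. Let $G$ be the corresponding solution of \eqref{RS}, given by \eqref{gauge}. Then $\|G\|\lesssim1$, and \eqref{GT} follows from \eqref{front} and \eqref{close}.

Finally, fix $t_0$. Solutions of \eqref{VW} that are close enough to $(V,W)$ at time $t_0$ satisfy the hypotheses of Lemma \ref{Stab} on $[t_0,T/\eps]$, with $\eta=\eps^{7/4}$ and $f=g=0$. By \eqref{stab}, the derivative of the flow $\Phi^{\mathcal Q}$ along $(V,W)$ has norm $\lessapprox\eps^{-1}$. Differentiating the phase in \eqref{gauge} adds a term of size $O(T/\eps)$. Hence $G$ is $\eps^{-2}$-stable when $C_0$ is large.
\end{proof}

\section{Large-scale profiles}\label{LS}

Let $\chi(X)=e^{-X^2}$. If $G$ solves \eqref{RS} on $[0,T_1]$, then so does
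\[
F_0(\tau,X)=\chi(X)\,G\big(\chi(X)^2\tau\big)
\]
for each $X\in\R$. The following proposition is a quantitative cubic counterpart of the description of large-scale profiles in \cite{HP}.

\begin{proposition}\label{LSProp}
There is an absolute constant $C_*$ with the following property. Let $G$ be $K$-stable on $[0,T_1]$, with $G(0)$ a trigonometric polynomial. Suppose that $0<a\le K^{-C_*}$ and $a\lambda\ge K^{C_*}$. Then the solution of \eqref{NLS} with data $a\chi(x/\lambda)G(0)$ satisfies
\[
\big\|u(t)-a\,e^{it\Delta_y}F_0(a^2t,x/\lambda)\big\|_{L^2(\R\times\T^2)}\lesssim K^{-2}a\lambda^{1/2},\qquad0\le t\le T_1/a^2.
\]
\end{proposition}

\begin{proof}
Below, $C$ denotes absolute constants. Write $u=ae^{it\Delta_y}F(a^2t,x/\lambda)$ and $\mu=(a\lambda)^{-2}$. Then
\begin{equation}\label{Feq}
i\partial_\tau F+\mu\partial_X^2F=\mathcal N_{\tau/a^2}(F),\qquad F(0)=F_0(0).
\end{equation}
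We must show that $\|F-F_0\|_{L^2_Xh_L}\lesssim K^{-2}$ on $[0,T_1]$. Stability is only known without the term $\mu\partial_X^2$. We therefore treat this term as a perturbation at bounded frequencies, and show that the remaining frequencies are exponentially small.

{\bf Step 1: analyticity of $F_0$.} By \eqref{alg}, the Taylor series of $G$ at any point of $[0,T_1]$ is majorized by that of the solution of $\dot g=CK^2g^3$, $g(0)=K$. Thus $G$ extends holomorphically to a complex $K^{-C}$-neighborhood of $[0,T_1]$, with norm at most $2K$. Consequently $F_0(\tau,\cdot)$ extends to a strip $|\operatorname{Im}X|\le\sigma_0=K^{-C}$, where its norm is $\lesssim Ke^{-(\operatorname{Re}X)^2}$. Shifting the contour gives
\begin{equation}\label{F0hat}
\|\widehat{F_0}(\tau,\xi)\|\lesssim Ke^{-\sigma_0|\xi|},\qquad0\le\tau\le T_1.
\end{equation}

{\bf Step 2: the linearized equation.} For $0<\sigma\le\sigma_0/4$, define
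\[
\varpi(\xi)=(1+\sigma|\xi|)e^{\sigma|\xi|},\qquad\|F\|_{\mathcal X}=\|\varpi(D_X)F\|_{L^2_Xh_L}.
\]
By \eqref{alg} and Young's inequality, $\mathcal N_t$ and $\mathcal R$ are trilinear on $\mathcal X$ with norm $\lesssim K^2/\sigma$. Let
\[
\mathcal Lv=2\mathcal R(F_0,F_0,v)+\mathcal R(F_0,v,F_0).
\]
For fixed $X$, the equation $i\partial_\tau v=\mathcal Lv$ is the linearization at $G$, in the time variable $\chi(X)^2\tau$. Its propagator therefore has norm at most $K$ on $L^2_Xh_L$.

The function $\log\varpi$ is even and $2\sigma$-Lipschitz. So \eqref{alg} and \eqref{F0hat} give
\begin{align*}
\|[\varpi(D_X),\mathcal L]v\|_{L^2_Xh_L}
&\lesssim K^4\|v\|_{\mathcal X}\iint\big(e^{2\sigma(|\xi|+|\xi'|)}-1\big)e^{-\sigma_0(|\xi|+|\xi'|)}\,d\xi\,d\xi'\\
&\le\sigma K^C\|v\|_{\mathcal X}.
\end{align*}
Fix $\sigma$ to be a large enough negative power of $K$, and apply Duhamel's formula to $\varpi(D_X)v$. The commutator is absorbed, and for $\tau_1\le T_1$ we obtain
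\begin{equation}\label{lin}
i\partial_\tau v=\mathcal Lv+f,\quad v(0)=0\quad\Longrightarrow\quad\sup_{[0,\tau_1]}\|v\|_{\mathcal X}\le2K\int_0^{\tau_1}\|f\|_{\mathcal X}.
\end{equation}
With this choice of $\sigma$, the trilinear norms and $\|F_0\|_{\mathcal X}$ are at most $K^C$.

{\bf Step 3: a truncated equation.} Let $\Pi$ be the projection on $|\xi|\le\Xi$, where $\Xi$ will be chosen in Step 4 and $\mu\Xi^2\le1$. Let $F_1$ solve the ordinary differential equation in $\mathcal X$
\[
i\partial_\tau F_1+\mu\Pi\partial_X^2F_1=\mathcal N_{\tau/a^2}(F_1),\qquad F_1(0)=F_0(0).
\]
Suppose that $\|F_1-F_0\|_{\mathcal X}\le\theta\le1$ on $[0,\tau_1]$. Then $\|\partial_\tau F_1\|_{\mathcal X}\le K^C$ there. The trilinear map $\mathcal M_t=\int_0^t(\mathcal N_{t'}-\mathcal R)\,dt'$ is periodic in $t$, so its norm is at most $K^C$. We make the normal form transformation
\[
v=F_1-F_0+ia^2\mathcal M_{\tau/a^2}(F_1).
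\]
Then $v(0)=0$ and
\[
i\partial_\tau v=\mathcal R(F_1)-\mathcal R(F_0)-\mu\Pi\partial_X^2F_1-a^2D\mathcal M_{\tau/a^2}(F_1)\,\partial_\tau F_1=\mathcal Lv+f,
\]
with $\|f\|_{\mathcal X}\le K^C(\theta^2+a^2+\mu\Xi^2)$. By \eqref{lin},
\[
\|F_1-F_0\|_{\mathcal X}\le K^{C_1}(\theta^2+a^2+\mu\Xi^2)\qquad\text{on }[0,\tau_1],
\]
for an absolute constant $C_1$. Take $\theta=K^{-C_1-2}$, and assume that
\begin{equation}\label{cond}
a^2+\mu\Xi^2\le\theta^2.
\end{equation}
The right side above is then at most $\theta/2$. By continuity, $F_1$ exists on $[0,T_1]$ and satisfies $\|F_1-F_0\|_{\mathcal X}\le K^{-2}$.

{\bf Step 4: removing the truncation.} We now work in $\mathcal Y=H^1_Xh_L$. On this space $e^{i\mu\tau\partial_X^2}$ is unitary and $\mathcal N_t$ has norm $\lesssim K^2$. We have $\|F_1\|_{\mathcal Y}\le K^C$, and $F_1$ solves \eqref{Feq} up to the error $\mu(1-\Pi)\partial_X^2F_1$. The $\mathcal Y$ norm of this error is at most $K^Ce^{-\sigma\Xi/2}$. As long as $\|F-F_1\|_{\mathcal Y}\le1$, Gronwall's inequality gives
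\[
\|F-F_1\|_{\mathcal Y}\le K^C\exp\big(K^C-\sigma\Xi/2\big),
\]
with $C$ independent of $\Xi$. If $\Xi$ is a large enough power of $K$, the right side is at most $K^{-2}$, and the bound holds on all of $[0,T_1]$. Finally, \eqref{cond} holds when $C_*$ is large.
\end{proof}

\section{Superposition of profiles}\label{Sup}

\subsection{Proof of Theorems \ref{Thm1} and \ref{Thm2}}
We first combine the two previous sections.

\begin{proposition}\label{Block}
There is an absolute constant $c_0>0$ with the following property. Let $t_*$ be large, $T=t_*^{c_0}$ and $\eps=T^{-C_0}$. For every $\delta\in[1/T,1]$ and every integer $N\in[N_0,\eps^{-1}]$, there is $\phi\in H^\infty(\R\times\T^2)$ such that
\begin{align*}
\|\phi\|_{H^\ell}&\lesssim_\ell\delta(1+\eps N^\ell)&&\text{for }\ell\ge0,\\
\|P_{\ge c_1NT}S(t)\phi\|_{L^2}&\gtrsim\delta\eps/T&&\text{for }t_*/2\le t\le t_*.
\end{align*}
\end{proposition}

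\begin{proof}
Take $G$ from Proposition \ref{CasProp}, and set
\[
K=\eps^{-2},\qquad a=K^{-C_*-2},\qquad\lambda=\delta^2/a^2,\qquad\phi=a\chi(x/\lambda)G(0).
\]
Then $a\lambda^{1/2}=\delta$ and $a\lambda\ge K^{C_*}$. The first bound follows from \eqref{G0}. The time $T/(\eps a^2)$ is a fixed power of $T$, and we define $c_0$ so that it equals $t_*$.

If $t_*/2\le t\le t_*$ and $\chi(X)^2\ge1/2$, then $\chi(X)^2a^2t$ lies in the range of \eqref{GT}. Hence $\|P_{\ge c_1NT}F_0(a^2t)\|_{L^2_{X,y}}\gtrsim\eps/T$. Since $K^{-2}\ll\eps/T$, Proposition \ref{LSProp} gives the second bound.
\end{proof}

The next lemma is proved at the end of the section.

\begin{lemma}\label{Glue}
Let $f,\phi_k\in H^\infty$, $k\ge k_0$, with $\sum_k\|\phi_k\|_{H^1}<\infty$. Suppose that $\|P_{\ge M_k}S(t)\phi_k\|_{L^2}>m_k$ for all $t$ in a compact interval $J_k$. Then there are $x_k\in\R$ such that $u_0=f+\sum_k\phi_k(x-x_k,y)$ satisfies
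\[
\|P_{\ge M_k}S(t)u_0\|_{L^2}\ge m_k\qquad\text{for all }k\ge k_0\text{ and }t\in J_k.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $c=c_0/2$ and $s>1$. For large $k$, let $\phi_k$ be given by Proposition \ref{Block} with
\[
t_*=2^k,\qquad\delta=k^{-2},\qquad N=\lfloor\eps^{-1/s}\rfloor.
\]
Then $\eps N^s\simeq_s1$, so $\|\phi_k\|_{H^s}\lesssim_sk^{-2}$. Given $f\in H^\infty$, apply Lemma \ref{Glue} with $J_k=[2^{k-1},2^k]$. The resulting datum satisfies $\|u_0-f\|_{H^s}\lesssim_s1/k_0$. For $t\in J_k$ and $k\ge k_0$,
\[
\|S(t)u_0\|_{H^s}\gtrsim_s(NT)^s\,\frac{\eps}{k^2T}\gtrsim_s\frac{T^{s-1}}{k^2}\gtrsim_s\frac{t^{2c(s-1)}}{(\log t)^2}.
\]
Since $H^\infty$ is dense in $H^s$ and $k_0$ is arbitrarily large, this proves (2). The set in (1) is therefore dense. It equals
\[
\bigcap_{n\ge1}\ \bigcup_{t>n}\big\{u_0\in H^s:\ \|S(t)u_0\|_{H^s}>n\,t^{c(s-1)}\big\},
\]
which is a $G_\delta$ set because $S(t)$ is continuous.
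\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Repeat the construction with $N=\lceil N_0\rceil$. Now $\|\phi_k\|_{H^\ell}\lesssim_\ell k^{-2}$ for every $\ell$. Thus $u_0\in H^\infty$, and $u_0\to f$ in $H^\infty$ as $k_0\to\infty$. For $t\in J_k$ and large $k$ we have $c_1NT\ge t^c$, and so
\[
\|P_{\ge t^c}S(t)u_0\|_{L^2}\gtrsim k^{-2}T^{-C_0-1}\gtrsim(\log t)^{-2}\,t^{-2c(C_0+1)}.
\]
With $s_0=2C_0+3$, the quantity in \eqref{smooth} tends to infinity. The set defined by \eqref{smooth} is a $G_\delta$ set for the same reason as before.
\end{proof}

\subsection{Proof of Lemma \ref{Glue}}
Write $\phi^z=\phi(x-z,y)$. Let $g,\phi\in H^\infty$ and let $J\ni0$ be a compact interval. The sets $\{S(t)g\}_{t\in J}$ and $\{S(t)\phi\}_{t\in J}$ are compact in the algebra $H^2(\R\times\T^2)$. Every cubic product containing both $S(t)g$ and $(S(t)\phi)^z$, or their conjugates, therefore tends to zero in $H^2$ as $z\to\infty$, uniformly on $J$. So $S(t)g+(S(t)\phi)^z$ solves \eqref{NLS} up to an error tending to zero in $L^1(J;H^2)$. By Gronwall's inequality and continuity,
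\[
\sup_{t\in J}\big\|S(t)(g+\phi^z)-S(t)g-(S(t)\phi)^z\big\|_{H^2}\to0.
\]
The last two terms are asymptotically orthogonal, also after applying $P_{\ge M}$. Hence, for each $M$ and uniformly on $J$,
\begin{equation}\label{pyth}
\|P_{\ge M}S(t)(g+\phi^z)\|_{L^2}^2\to\|P_{\ge M}S(t)g\|_{L^2}^2+\|P_{\ge M}S(t)\phi\|_{L^2}^2.
\end{equation}

We choose the $x_k$ inductively so that the partial sum $g_k=f+\sum_{l\le k}\phi_l^{x_l}$ satisfies $\|P_{\ge M_l}S(t)g_k\|_{L^2}>m_l$ on $J_l$ for all $k_0\le l\le k$. At each step these are finitely many strict inequalities on compact intervals. By \eqref{pyth} they hold once $x_k$ is large. Since $g_k\to u_0$ in $H^1$, the continuity of $S(t)$ gives the result. \qed

\section{Appendix: the frequency set, the background and the dyadic model}

\subsection{Proof of Lemma \ref{Geo}}
If $z$ has argument in $\frac\pi4\Z$, then
\begin{equation}\label{angle}
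|\operatorname{Re}(Zz)|\ge N|z|/\sqrt2.
\end{equation}
All the numbers $\zeta$, all points of $\Sq$, and all nonzero differences of points of $\Sq$ have such an argument. Recall also that any three vertices of a rectangle form a right triangle.

(1) A circle whose diameter is a side of $\Sq$ contains only two points of $\mathbb L$. The circle circumscribed to $\Sq$ contains only the four points of $\Sq$.

(2) Let $w\ne w'$ be in $\Sq$ and let $p=p(\zeta)$. By \eqref{angle},
\[
(p-w)\cdot(w'-w)=Z\zeta\cdot(w'-w)+O(1)\ne0.
\]
So the right angle is not at $w$ or $w'$. It is not at $p$ either, since $|p|$ is large.

(3) Let the three vertices be $w\in\Sq$, $p=p(\zeta)$ and $p'=p(\zeta')$, and write $\omega=\omega(\zeta)$, $\omega'=\omega(\zeta')$. The ratio $\zeta'/\zeta$ is one of $\rho$, $\rho(1\pm i)$, $i\rho$, with $\rho\in\pm2^{\Z}$. In the last case $\omega'=-\omega$.

\emph{The right angle is at $w$.} Then
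\[
0=(p-w)\cdot(p'-w)=|Z|^2\,\zeta\cdot\zeta'+O\big(|Z|(|\zeta|+|\zeta'|)\big).
\]
For large $N$ this forces $\zeta'=i\rho\zeta$. Write $w=\nu\omega$, with $\nu\in\{\pm1,\pm i\}$. Since $(\omega-w)\cdot(-\omega-w)=0$, the equation becomes
\[
\operatorname{Re}\Big(Z\zeta\overline\omega\,\big[i\rho(1-\overline\nu)-(1+\overline\nu)\big]\Big)=0.
\]
For $\nu=1,-1,i,-i$, the bracket equals respectively
\[
-2,\qquad2i\rho,\qquad(i-1)(\rho+1),\qquad(1+i)(\rho-1).
\]
By \eqref{angle} it must vanish. So $(\nu,\rho)$ is $(-i,1)$ or $(i,-1)$, and in both cases $p,p'$ are the parents of a family containing $w$.

\emph{The right angle is at $p$.} Then
\begin{equation}\label{atp}
(Z\zeta+\omega-w)\cdot\big(Z(\zeta'-\zeta)+\omega'-\omega\big)=0.
\end{equation}
Suppose that $\zeta'=i\rho\zeta$. All terms containing $Z$ are integer multiples of $N$. The remaining term is $-2(\omega-w)\cdot\omega\in\{0,-1,-2\}$, so it vanishes, and $w=\omega$. Then \eqref{atp} reads $|Z\zeta|^2+2Z\zeta\cdot\omega=0$, which is impossible.

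In the other cases, \eqref{atp} gives $|Z\zeta|^2(\rho-1)=O(|Z\zeta|(1+|\rho|))$. Since $|\rho-1|\ge(1+|\rho|)/3$ unless $\rho=1$, we get $\zeta'=(1\pm i)\zeta$. Thus $p$ is a parent of $p'$, and the vertex $w_0\in\Sq$ of their family also satisfies \eqref{atp}. It follows that $(w-w_0)\cdot(p'-p)=0$. As $p'-p=\pm iZ\zeta+O(1)$, \eqref{angle} gives $w=w_0$.

(4) The value $\omega=\omega(\zeta)$ determines $\zeta$ up to a real factor. So $\Lambda$ lies on the four lines $\ell_\omega=\omega+\R Z\zeta$. Fix $n\notin\Sq$ and its neighbor $w\in\Sq$. The other neighbor lies on the line through $n$ orthogonal to $n-w$. It suffices to show that this line is not one of the $\ell_\omega$.

If it were, $n$ would be the orthogonal projection of $w$ on $\ell_\omega$, and so $0<|n-\omega|\le|w-\omega|\le\sqrt2$. The Gaussian integer $n-\omega$ would then have argument in $\frac\pi4\Z$. This is impossible, because it is a real multiple of $Z\zeta$. \qed

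\subsection{Proof of Lemma \ref{Per}}
We look for a solution of the form
\[
V_{\pm\beta}=\sqrt{1+q}\,e^{i(\psi/2+\varphi/4)},\qquad V_{\pm i\beta}=\sqrt{1-q}\,e^{i(\psi/2-\varphi/4)}.
\]
This is the two-mode case of the toy model of \cite{CKSTT}. With $g=1+2\cos\varphi$, the system \eqref{square} becomes
\[
\dot q=-4(1-q^2)\sin\varphi,\qquad\dot\varphi=4qg,\qquad\dot\psi=2(2-g).
\]
The quantity $e=(1-q^2)g$ is conserved. For $0<e<3$, its level set in $\{|q|<1,\ |\varphi|<2\pi/3\}$ is a periodic orbit of $(q,\varphi)$, symmetric in both axes. Start at $\varphi=\psi=0$ with $q>0$. During the first quarter of the period, $\varphi$ increases to the value $\varphi_e$ at which $g=e$, and $\psi$ changes by
\[
\Psi(e)=\int_0^{\varphi_e}\frac{2-g}{2\sqrt{g(g-e)}}\,d\varphi.
\]
The function $\Psi$ is continuous, and $\Psi(2)<0$. For $e<2$ the integrand is negative only when $\varphi<\pi/3$, and there it is at least $-1/2$. As $e\to0$ the positive part of the integral tends to $+\infty$ by Fatou's lemma, since $1/g$ is not integrable at $2\pi/3$. So $\Psi(e)=0$ for some $e\in(0,2)$.

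Fix this $e$. On the first quarter of the period, $\psi$ decreases by at most $\pi/6$ and then returns to $0$. By symmetry, $\psi$ is odd, has half the period of $(q,\varphi)$, and satisfies $|\psi|\le\pi/6$. Hence $V_*=V$ is periodic, and each component has argument at most $\pi/12+\pi/6=\pi/4$ in absolute value. Moreover $V(-t)=\overline{V(t)}$, and a shift by half a period exchanges $V_{\pm\beta}$ with $V_{\pm i\beta}$. The four averages are therefore real, equal and positive.

The system \eqref{square} on $\C^4$ has the Hamiltonian
\[
-\tfrac12\sum_w|V_w|^4+4\operatorname{Re}\big(V_\beta V_{-\beta}\overline{V_{i\beta}V_{-i\beta}}\big).
\]
It has three further commuting integrals, namely $\sum_w|V_w|^2$, $|V_\beta|^2-|V_{-\beta}|^2$ and $|V_{i\beta}|^2-|V_{-i\beta}|^2$. These generate a torus of phase rotations. Along $V_*$ their vector fields are independent, because no component vanishes. They preserve the moduli $|V_w|$ and the product in the Hamiltonian, whereas the flow moves $(q,\varphi)$. All four vector fields are thus independent along $V_*$. Their joint orbit through $V_*(0)$ is compact, since $V_*$ is periodic. The Liouville--Arnold theorem \cite[\S49--50]{Ar} provides action-angle coordinates in a neighborhood of this orbit. \qed

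\subsection{Proof of Lemma \ref{Dya}}
The system is an ordinary differential equation in the space with norm $(\sum_j2^jb_j^2)^{1/2}$. Each equation is linear in $b_j$ with a nonnegative source, so $b_j\ge0$. The partial energies $H_j=\sum_{l\le j}2^lb_l^2$ satisfy
\[
\partial_\tau H_j=-2^{j+2}b_j^2b_{j+1}\le0.
\]
Letting $j\to\infty$ shows that the norm is conserved, so the solution is global.

Let $\Sigma=\sup_j2^{-j}H_j$. This function is nonincreasing, and $b_j^2\le\Sigma$. We claim that
\begin{equation}\label{drop}
\Sigma(\tau_0)\le r^2\quad\Longrightarrow\quad\Sigma(\tau_0+4/r)\le\tfrac34r^2.
\end{equation}
By translation and scaling we may take $\tau_0=0$ and $r=1$. Suppose that $2^{-j}H_j(4)>3/4$ for some $j$. On $[0,4]$ we then have
\[
b_j^2=2^{-j}(H_j-H_{j-1})\ge\tfrac34-\tfrac12=\tfrac14,\qquad\partial_\tau b_{j+1}\ge\tfrac14-2b_{j+1}.
\]
Hence $b_{j+1}\ge1/10$ on $[1,4]$. So $2^{-j}H_j$ decreases by at least $3/10$ on that interval, a contradiction. Iterating \eqref{drop} from $\Sigma(0)=1$ gives
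\begin{equation}\label{sup}
\sup_jb_j(\tau)\lesssim(1+\tau)^{-1}.
\end{equation}

Let $j_*$ be the least integer with $2^{j_*}\ge4T^2$, so that $2^{j_*}<8T^2$. Set $\alpha_j=T\sup_{[0,T]}b_j$. Conservation of the norm gives $\alpha_{j_*}\le1/2$, and $\partial_\tau b_{j+1}\le b_j^2$ gives $\alpha_{j+1}\le\alpha_j^2$. Therefore
\begin{equation}\label{tail}
b_{j_*+l}\le T^{-1}2^{-2^l}\qquad\text{on }[0,T],\quad l\ge0.
\end{equation}
The bound \eqref{decay} follows from \eqref{sup} for $j\le j_*$ and from \eqref{tail} for $j>j_*$.

Finally, let $T/4\le\tau\le T$. By \eqref{sup}, the indices with $2^j<c_2T^2$ contribute at most $1/4$ to $\sum_j2^jb_j^2=1$ if $c_2$ is small. By \eqref{tail}, so do the indices $j\ge j_*+2$. The remaining indices carry at least half of the sum and satisfy $2^j<16T^2$. This proves \eqref{front}. \qed

\end{document}
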